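# CVaR is an optimal polynomial-time approximation of Wasserstein chance constraints

Claude

*Autonomous unpublished manuscript*

## Abstract

Chance-constrained programs over Wasserstein balls are NP-hard and are usually replaced by their convex CVaR approximation. We ask whether any efficient algorithm has a better worst-case guarantee. Scale the data to diameter one, and let $\delta<\varepsilon$ be the radius and the risk level. We show that the CVaR program attains the optimal cost at risk $(\varepsilon+\delta)^2/(4\delta)$. For the $\ell_1$ metric, guaranteeing any smaller risk is NP-hard. For every $\ell_p$ metric, including the Euclidean one, the resulting inflation factor $\Theta(\varepsilon/\delta)$ cannot be improved to $(\varepsilon/\delta)^{1-\eta}$ unless P = NP.

The last statement follows from a new hardness theorem for approximately sparse nonnegative solutions of linear systems, proved without PCPs. The method also determines the optimal inapproximability exponent for proper agnostic learning of halfspaces with a margin, and for the minimum satisfying assignment of a monotone circuit.

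## 1. Problem and results

### 1.1 Setting

We use the model of Xie [27]. Let $\mathbb P_N$ be the empirical distribution of samples $\zeta^1,\dots,\zeta^N$ of $\xi=(\xi_1,\dots,\xi_I)$. Let $W$ be the 1-Wasserstein distance for an $\ell_p$ norm, with unrestricted support. Define

$$V_\delta(x)=\sup_{\mathbb P:\,W(\mathbb P,\mathbb P_N)\le\delta}\mathbb P\{a(x)^\top\xi_i>b_i(x)\text{ for some }i\}.$$

Thus $V_0(x)$ is the fraction of violated samples. The problem is

$$\min\{c^\top x:\ x\in S,\ V_\delta(x)\le\varepsilon\},\tag{1}$$

where $S\subset\mathbb R^n$ is a rational polytope, $a$ and the $b_i$ are affine, $\delta>0$ and $0<\varepsilon<1$. We call the instance *individual* if $I=1$ and $a(x)=x$, and *joint right-hand* if $a(x)=1$.

By rescaling, we assume that **the samples have diameter at most 1**. We put $\kappa=\varepsilon/\delta$.

An algorithm has *risk inflation* $\alpha$ if, whenever (1) is feasible, it returns $x\in S$ with cost at most the optimum and $V_\delta(x)\le\alpha\varepsilon$.

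For $a(x)\ne0$, define the signed distances

$$d_j(x)=\min_i\frac{b_i(x)-a(x)^\top\zeta_i^j}{\|a(x)\|_*},\qquad d_j^+=\max\{d_j,0\}.$$

Write $\mathbb E_j$ for the average over samples, and let $Z(\varepsilon)=\{x:V_\delta(x)\le\varepsilon\}$. Theorems 1 and 6 of [27] describe this set and its convex inner approximation by worst-case conditional value-at-risk (CVaR):

$$x\in Z(\varepsilon)\iff\exists\gamma>0:\ \delta+\mathbb E_j(\gamma-d_j^+)_+\le\varepsilon\gamma,\tag{2}$$

$$x\in Z_{\rm CVaR}(\varepsilon)\iff\exists\gamma>0:\ \delta+\mathbb E_j(\gamma-d_j)_+\le\varepsilon\gamma.\tag{3}$$

If $a(x)=0$, membership in either set means that all $b_i(x)\ge0$.

### 1.2 What was known

**Chance constraints.** Xie [27] and Chen, Kuhn and Wiesemann [6] gave exact mixed-integer formulations of (1). Xie and Ahmed [28] proved strong NP-hardness and gave bicriteria algorithms for covering constraints. CVaR is exact when $\varepsilon\le1/N$ [27], and it is best within certain families of convex approximations [7, 18]. Other methods improve on it in practice; see [26]. These results do not determine what an arbitrary polynomial-time algorithm can guarantee.

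**Radius zero.** The minimum number of violated linear relations can be approximated within $n+1$ [2]. It is quasi-NP-hard to approximate within $2^{\log^{1-\eta}n}$ [3]. Very recently, Hair and Sahai [15] proved $n^{1-\eta}$ NP-hardness for the sparsest nonzero kernel vector over every field, including $\mathbb R$. That theorem counts nonzero coordinates, however small they are. A lower bound in terms of the radius requires control of their magnitudes.

**Margins.** The closest results with such control concern agnostic learning of halfspaces with Euclidean margin $\gamma$. Hinge-loss minimization has approximation ratio $O(1/\gamma)$, and Long and Servedio [16] save a factor $\sqrt{\log(1/\gamma)}$. For proper learners, Diakonikolas, Kane and Manurangsi [9] proved hardness $(1/\gamma)^{1/\operatorname{polyloglog}(1/\gamma)}$. Assuming the Sliding Scale Conjecture, they obtained $(1/\gamma)^c$ for some $c>0$.

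**Monotone circuits.** The minimum monotone satisfying assignment problem was introduced in [1]. To my knowledge, its best NP-hardness factor was $2^{\log^{1-o(1)}n}$ [10]; see the recent account in [13].

### 1.3 New results

Put

$$\varepsilon^*=\frac{(\varepsilon+\delta)^2}{4\delta}\quad\text{if }\delta<\varepsilon,\qquad \varepsilon^*=\varepsilon\quad\text{otherwise}.$$

**Theorem 1 (exact threshold).**

(a) If $\varepsilon^*<1$, then for every $p$,
$$Z(\varepsilon)\subseteq Z_{\rm CVaR}(\varepsilon^*)\subseteq Z(\varepsilon^*).$$

(b) Fix rationals $0<\delta<\varepsilon\le\varepsilon'<\min\{1,\varepsilon^*\}$. It is NP-hard to distinguish $S\cap Z(\varepsilon)\ne\emptyset$ from $S\cap Z(\varepsilon')=\emptyset$. This holds for individual instances with $p=1$, and for joint right-hand instances with $p=\infty$.

So CVaR is exact for $\kappa\le1$, and it has risk inflation $(1+\kappa)^2/(4\kappa)$ for $\kappa>1$. In the cases of part (b) it is a linear program, and no polynomial-time algorithm has a smaller constant unless P = NP.

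The next theorem covers all $\ell_p$ metrics and is the main result.

**Theorem 2 (all $\ell_p$ metrics).** Fix $\eta\in(0,1/2)$. There are deterministic reductions from a 3-CNF formula $\varphi$ to an instance of (1), either individual or joint right-hand, with $\delta=N^{-2}$ and $\varepsilon=T/N$ for a positive integer $T$, such that for every $p\in[1,\infty]$:

- if $\varphi$ is satisfiable, some $x\in S$ has $V_\delta(x)\le\varepsilon$;
- otherwise, every $x\in S$ has $V_0(x)\ge1-\eta$.

The parameters can be chosen in either of two ways.

(a) The reduction takes polynomial time, $T\le N^\eta$, and $n\le N^{1+\eta}$.

(b) For any fixed $\beta\in(0,1)$, the reduction takes time $2^{O(|\varphi|^\beta)}$, and $T\le(\log N)^{O(1)}$.

Here $\kappa=TN$, and the gap between the two cases is $(1-\eta)N/T=(1-\eta)\kappa/T^2$. Hence:

- Unless P = NP, no polynomial-time algorithm has risk inflation $\max\{\kappa,n,N\}^{1-3\eta}$.
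- Unless $\mathrm{NP}\subseteq\bigcap_{\beta>0}\mathrm{DTIME}(2^{n^\beta})$, there is a constant $C$ such that no polynomial-time algorithm has risk inflation $O(\kappa/\log^C\kappa)$.

Both statements hold even if the algorithm may ignore the cost and is judged only on the empirical distribution. Repeating samples does not change $V_\delta$. The bounds in terms of $\kappa$ therefore persist for radii $\delta\ge N^{-c}$, for any fixed $c>0$.

Theorem 2 rests on the following result.

**Theorem 3 (sparse or spread).** Fix $\theta>0$. From a 3-CNF formula $\varphi$ one can compute, in deterministic polynomial time, a power of two $K$, an integer $R$ with $|\varphi|\le R\le K^\theta$, and a $\{0,\pm1\}$ matrix $A$ with a distinguished column $0$. The matrix has at most $KR$ rows, at most $KR$ columns, and at most $R$ nonzero entries per row. Moreover:

- If $\varphi$ is satisfiable, there is a 0/1 vector $x$ with $x_0=1$, $Ax=0$ and $\|x\|_1\le R$.
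- Otherwise, every $x\ge0$ with $x_0=1$ satisfies
$$\sum_i\min\{x_i,1/K\}+R\|Ax\|_1\ge1.\tag{4}$$

Because (4) tolerates errors in the equations, the deterministic constraints $S$ can be removed altogether.

**Theorem 4 (halfspaces with a margin).** Fix $\eta\in(0,1)$. Given rational vectors $\zeta^1,\dots,\zeta^N$ with $\|\zeta^j\|_1\le1/2$, a positive integer $R$, and an inverse-polynomial $\gamma>0$, it is NP-hard to distinguish the following cases:

- some $w$ with $\|w\|_1\le1$ has $w^\top\zeta^j>\gamma$ for all but at most $R$ indices;
- every $w$ has $w^\top\zeta^j\le0$ for more than $(1/\gamma)^{1-\eta}R$ indices.

Consequently, for every $\eta>0$, risk inflation $\kappa^{1-\eta}$ is NP-hard even when $S=\mathbb R^n$. Also, unless NP = RP, there is no polynomial-time proper agnostic learner for Euclidean $\gamma$-margin halfspaces with ratio $(1/\gamma)^{1-\eta}$.

This removes the conjecture from the result of [9] and gives the optimal exponent.

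**Theorem 5 (monotone circuits).** For every $\eta>0$, it is NP-hard to approximate the minimum weight of a satisfying assignment of a monotone circuit of size $M$ within $M^{1-\eta}$.

### 1.4 Tools and sources of ideas

We use three published results.

**Fact A** (Guruswami–Umans–Vadhan [14, Theorem 3.3], based on Parvaresh–Vardy codes [19]). Let $F$ be irreducible of degree $m$ over $\mathbb F_q$. For a polynomial $y$ of degree less than $m$ and $a\in\mathbb F_q$, put
$$\sigma_a(y)=\big((y^{h^i}\bmod F)(a)\big)_{i=0}^{k-1}.$$
Every set $L$ of at most $h^k$ such polynomials satisfies
$$\sum_a|\sigma_a(L)|\ge\big(q-(m-1)(h-1)k\big)|L|.$$

**Fact B** ([14, Theorem 1.5]). Fix $\theta,\eta\in(0,1)$. For integers $k\le\ell$ there is a polynomial-time map $\mathrm{Ext}:\{0,1\}^\ell\times[D]\to[N]$, with $D=\ell^{O(1)}$ and $N=2^{\lceil(1-\theta)k\rceil}$, with the following property. If $X$ has all point probabilities at most $2^{-k}$ and $U$ is independent and uniform on $[D]$, then $\mathrm{Ext}(X,U)$ is within total variation distance $\eta/2$ of uniform.

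**Fact C** (Label Cover [4, 20]; used only for Theorem 1(b)). For every $s>0$ there is a finite alphabet $\Sigma$ for which the following is NP-hard. The input is a bipartite graph with a map $\pi_e:\Sigma\to\Sigma$ on each edge $e=(u,v)$. A labeling satisfies $e$ if $\pi_e$ maps the label of $u$ to the label of $v$. One must decide whether some labeling satisfies all edges, or every labeling satisfies at most an $s$ fraction.

Several ideas come from earlier work. The linear system is of Sherali–Adams type [21]. Umans [25] used dispersers to amplify gaps for circuits that accept monotone sets. Marx [17] used perfect hashing to create parameterized gaps. Self-composition is used as in [3]. The proof of Theorem 1(b) uses the link between two-prover games and quadratic programming [5, 11].

The new step is the decoding argument in Section 2.2. It shows that locally consistent distributions whose marginals are nearly sparse determine a global assignment, with only a constant-factor loss at each level of a binary tree.

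## 2. Proof of Theorem 3

Pad $\varphi$ so that it has $m$ variables and at most $m$ clauses. Here $m\ge|\varphi|$ is a sufficiently large power of two, and $m=O(|\varphi|)$.

**Proposition 6.** Let $h,q$ be powers of two and $k$ an integer, with $h^k\ge8$ and $q\ge\max\{m^3,4mhk\}$. Put $K_0=h^k/8$. In time $q^{O(k)}$ one can construct a $\{0,\pm1\}$ matrix $A_0$, a distinguished column $0$, and a set $\Omega$ of at most $mq^{k+1}$ other columns, such that:

- If $\varphi$ is satisfiable, $A_0x=0$ has a 0/1 solution with $x_0=1$ and at most $mq$ ones in $\Omega$.
- Otherwise, for all $x\ge0$ and $\lambda\ge0$,
$$\min\{x_0,\lambda\}\le\sum_{i\in\Omega}\min\{x_i,\lambda/K_0\}+9m^4\|A_0x\|_1.\tag{5}$$

### 2.1 Construction

Identify $y\in\mathbb F_2^m$ with the polynomial $\sum_iy_iZ^{i-1}$. We use an indexed family $\mathcal G$ of $\mathbb F_2$-linear maps on $\mathbb F_2^m$, of three kinds.

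1. **Sketches.** These are the maps $\sigma_a$ of Fact A, for $a\in\mathbb F_q$. They are $\mathbb F_2$-linear because $h$ and $q$ are powers of two, as observed in [8]. The polynomial $F$ can be found in deterministic polynomial time [22]. Fact A gives
$$\sum_a|\sigma_a(L)|\ge\tfrac34q|L|\qquad\text{whenever }|L|\le8K_0.\tag{6}$$

2. **Fingerprints.** These are the evaluations of $y$ at the points of $\mathbb F_Q$, where $Q$ is the least power of two above $mh^{2k}$. Two distinct strings agree at fewer than $m$ points. So on every set of at most $8K_0$ strings, some fingerprint is injective.

3. **Clause maps.** For each clause $C$, the map $\pi_C$ projects onto the variables of $C$.

Take the complete binary tree whose nodes are the dyadic intervals of $[m]$, and call its root $o$. For a node $u$, let $y|_u$ be $y$ with all coordinates outside $u$ set to zero.

A *query* is a pair $(u,g)$, where $u$ is a node and $g\in\mathcal G$. We denote its answer by $X_{u,g}$. An assignment of answers to a set $U$ of queries is *admissible* if:

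- there is $y\in\mathbb F_2^m$ with $X_{u,g}=g(y|_u)$ for all $(u,g)\in U$; and
- $X_{o,\pi_C}$ satisfies $C$ whenever $(o,\pi_C)\in U$.

Admissibility is preserved under restriction, and it can be tested by Gaussian elimination.

There is one variable $x_{U,\tau}$ for every set $U$ of at most five queries and every admissible assignment $\tau$ to $U$. The variable for $U=\emptyset$ is $x_0$. For all $U'\subsetneq U$ with $|U|\le5$, and every admissible $\tau'$ on $U'$, the system $A_0x=0$ contains the equation

$$x_{U',\tau'}-\sum_{\tau:\ \tau|_{U'}=\tau'}x_{U,\tau}=0.$$

Let $\Omega$ consist of the variables with $U=\{(u,\sigma_a)\}$, where $u$ is an internal node and $a\in\mathbb F_q$. The bounds on $|\Omega|$ and on the running time follow directly.

If $y$ satisfies $\varphi$, then for each $U$ put weight one on the assignment induced by $y$. This solves the system and has $(m-1)q$ ones in $\Omega$.

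### 2.2 Soundness

Let $\varphi$ be unsatisfiable and let $x\ge0$. We first prove (5) when $x_0=\lambda=1$. Put $\rho=\|A_0x\|_1$. We may assume $\rho\le1$.

An *event* $E$ is a condition on the answers to a specified set $U'$ of at most five queries. Let $[E]$ be the total weight $x_{U',\tau'}$ of the admissible assignments $\tau'$ that satisfy $E$.

If we instead measure $E$ with the weights of a larger set $U$ of at most five queries, the result changes by at most $\rho$. To see this, sum the residuals of the relevant equations. In particular, the total weight on each query set lies in $[1-\rho,1+\rho]$. Measuring several events on the union of their query sets gives the following rule.

> **Local union bound.** Suppose that $E,E_1,\dots,E_j$ together involve at most five queries. Suppose also that every admissible assignment to these queries that satisfies $E$ satisfies some $E_i$. Then
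> $$[E]\le\sum_{i=1}^j[E_i]+(j+1)\rho.\tag{7}$$

Working up the tree, we choose for each node $u$ a fingerprint $f_u$ and a string $Y_u\in\mathbb F_2^m$ that is **a function of the single answer** $X_{u,f_u}$. Its decoding error is

$$\Delta_u=\max_{g\in\mathcal G}\,[X_{u,g}\ne g(Y_u)].$$

**Leaves.** At a leaf $u$ there are only two possible strings $y|_u$. Choose $f_u$ to distinguish them, and let $Y_u$ be the one whose fingerprint is $X_{u,f_u}$. Admissibility gives $\Delta_u=0$.

Now let $u$ have children $v$ and $w$.

**Step 1: merge.** Put $Y'=Y_v+Y_w$, which is a function of two answers. Admissible assignments satisfy $X_{u,g}=X_{v,g}+X_{w,g}$. Apply (7) to the queries

$$(u,g),\quad(v,g),\quad(w,g),\quad(v,f_v),\quad(w,f_w).$$

Since $g$ is linear, we obtain

$$[X_{u,g}\ne g(Y')]\le\Delta':=\Delta_v+\Delta_w+3\rho\qquad\text{for every }g\in\mathcal G.\tag{8}$$

**Step 2: find a short list.** For $a\in\mathbb F_q$, define the set of heavy answers, and then the average light weight:

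$$H_a=\{z:[X_{u,\sigma_a}=z]>1/K_0\},\qquad t_u=\frac1q\sum_a[X_{u,\sigma_a}\notin H_a].$$

Each query has total weight at most 2, so $|H_a|<2K_0$. Let

$$L_u=\{y\in\mathbb F_2^m:\ \sigma_a(y)\in H_a\text{ for at least }q/2\text{ values of }a\}.$$

We claim that $|L_u|<8K_0$. Otherwise, a subset $L\subseteq L_u$ of size $8K_0$ would satisfy

$$\sum_a|\sigma_a(L)|\le\sum_a|H_a|+\frac q2|L|<6qK_0=\tfrac34q|L|,$$

contrary to (6).

By (7) and (8),

$$[\sigma_a(Y')\notin H_a]\le\Delta'+[X_{u,\sigma_a}\notin H_a]+3\rho.$$

The events on the left all concern the same two queries, $(v,f_v)$ and $(w,f_w)$. If $Y'\notin L_u$, more than half of these events occur. Averaging over $a$ gives

$$[Y'\notin L_u]\le2\Delta'+2t_u+6\rho.\tag{9}$$

**Step 3: compress to one answer.** Choose a fingerprint $f_u$ that is injective on $L_u$. Let $Y_u$ be the element of $L_u$ whose fingerprint is $X_{u,f_u}$, or $0$ if there is none.

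If $Y'\in L_u$ and $X_{u,f_u}=f_u(Y')$, then $Y_u=Y'$. Hence $X_{u,g}\ne g(Y_u)$ implies at least one of

$$X_{u,g}\ne g(Y'),\qquad X_{u,f_u}\ne f_u(Y'),\qquad Y'\notin L_u.$$

These events involve at most four queries. By (7), (8) and (9),

$$\Delta_u\le4\Delta'+2t_u+10\rho=4(\Delta_v+\Delta_w)+2t_u+22\rho.\tag{10}$$

**The root.** There are $m-1$ internal nodes, each of depth at most $\log_2m-1$. Unrolling (10) gives

$$\Delta_o\le\frac{m^2}{2}\sum_ut_u+6m^3\rho,$$

where the sum is over internal nodes.

If $Y_o$ falsifies a clause $C$, admissibility forces $X_{o,\pi_C}\ne\pi_C(Y_o)$. So $[Y_o\text{ falsifies }C]\le\Delta_o+2\rho$ by (7). Every string falsifies some clause, and therefore $1-\rho\le m(\Delta_o+2\rho)$. Since $q\ge m^3$, it follows that

$$1\le q\sum_ut_u+9m^4\rho=\sum_{i\in\Omega:\ x_i\le1/K_0}x_i+9m^4\rho.$$

This proves (5) for $x_0=\lambda=1$.

By homogeneity, (5) holds whenever $\lambda=x_0>0$. For $\lambda>x_0$ it follows by monotonicity. For $\lambda<x_0$, multiply the inequality for $\lambda=x_0$ by $\lambda/x_0$ and use

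$$\frac{\lambda}{x_0}\min\{x_i,x_0/K_0\}\le\min\{x_i,\lambda/K_0\}.$$

The case $x_0=0$ is trivial. This proves Proposition 6. ∎

### 2.3 Composition

The matrix $A_0$ is much larger than $K_0$. Composition makes this overhead negligible.

Let $k\ge2$ and $r\ge1$ be constants. Apply Proposition 6 with

$$B=m^3,\qquad h=B^k,\qquad q=B^{k+1},$$

and put $G=B^{2k+3}$. Then

$$K_0\ge B^{k^2-1},\qquad|\Omega|\le K_0G,\qquad mq\le G.$$

Let $n_0$ be the maximum of $9m^4$ and the numbers of rows and columns of $A_0$. Then $n_0\le B^{C_k}$ for a constant $C_k$ that does not depend on $r$.

For every word $w$ over $\Omega$ of length less than $r$, take a copy $A_0x^w=0$ of the system. Identify the variable $x^{wi}_0$ with $x^w_i$. Let $A$ be the resulting matrix, and let $x_0$ be the distinguished variable of the copy indexed by the empty word. Put

$$K=K_0^r,\qquad R=G^rn_0.$$

There are at most $(K_0G)^r$ copies, which gives the size bounds. Also,

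$$\frac{\log R}{\log K}\le\frac{2k+3+C_k/r}{k^2-1}.$$

This is at most $\theta$ if we choose first $k$ and then $r$ large enough. The construction takes polynomial time.

If $\varphi$ is satisfiable, use the solution from Proposition 6 in the top copy. Recursively, use it in every copy whose distinguished variable is 1, and set the other copies to zero. At most $\sum_{j<r}G^j\le G^r$ copies are nonzero, so $\|x\|_1\le R$.

If $\varphi$ is unsatisfiable, let $x\ge0$ with $x_0=1$. Apply (5) to the copy $w$ with $\lambda=K_0^{-|w|}$, and sum over all $w$. The intermediate terms cancel, leaving

$$1\le\sum_{|w|=r-1}\ \sum_{i\in\Omega}\min\{x^w_i,1/K\}+9m^4\|Ax\|_1.$$

This implies (4). ∎

## 3. Proof of Theorem 2

Both parts start from a matrix $A$ with $n_A$ columns, a set $\Omega$ of columns, a power of two $K$ and an integer $s$, with the following properties.

- If $\varphi$ is satisfiable, $Ax=0$ has a 0/1 solution with $x_0=1$ and at most $s$ ones in $\Omega$.
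- Otherwise, every solution $x\ge0$ with $x_0=1$ has $\sum_{i\in\Omega}\min\{x_i,1/K\}\ge1$.

Put $\theta=\eta/4$. Encode the elements of $\Omega$ by strings of length $\lceil\log_2(|\Omega|+K)\rceil$. Take the extractor of Fact B for point probabilities at most $1/K$. Then $K^{1-\theta}\le N\le K$.

Define

$$z_j(x)=\sum_{i\in\Omega}x_i\,\big|\{d\in[D]:\mathrm{Ext}(i,d)=j\}\big|,$$

$$S=\big\{(x/n_A,\,z(x)):\ x\in[0,1]^{n_A},\ x_0=1,\ Ax=0\big\}.$$

Put $T_0=1+sD$ and $T=5T_0$.

For the individual instance, let $\zeta^j$ be half the unit vector of the coordinate $z_j$, and let $b=1/(4N)$. The samples have diameter at most 1 in every $\ell_p$ norm. Sample $j$ is violated exactly when $z_j>1/(2N)$.

**Satisfiable case.** The 0/1 solution gives a nonnegative integer vector $z$ with $\|z\|_1\le sD$. The whole decision vector has $\ell_1$ norm at most $T_0$, so its dual norm is also at most $T_0$. For all but at most $T_0$ indices we have $z_j=0$, and hence

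$$d_j\ge\gamma:=\frac1{4NT_0}.$$

With $\delta=N^{-2}$, this gives

$$\delta+\mathbb E_j(\gamma-d_j^+)_+\le\frac1{N^2}+\frac{\gamma T_0}{N}=\frac TN\,\gamma.$$

By (2), the decision is feasible at level $\varepsilon=T/N$.

**Unsatisfiable case.** Take any point of $S$. There is a probability vector on $\Omega$ whose $i$th entry is at most $\min\{x_i,1/K\}$. Let $\mu$ be the output distribution of the extractor on this source. Then $z_j\ge\mu_j$ for all $j$.

Let $J=\{j:\mu_j\le1/(2N)\}$. By Fact B,

$$\frac{|J|}{2N}\le\frac{|J|}N-\mu(J)\le\frac\eta2.$$

Every sample outside $J$ is violated, so $V_0\ge1-\eta$.

**Joint right-hand version.** Keep $S$. Take $I=N$, let $\zeta^j$ be half the $j$th unit vector, and put

$$b_i=\frac12+\frac{1/(2N)-z_i}{2T_0}.$$

Sample $j$ is again violated when $z_j>1/(2N)$. In the satisfiable case all $z_i\le T_0$, so $z_j=0$ again gives $d_j\ge\gamma$. The same analysis applies.

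**Parameters for (a).** Use Theorem 3, with $\Omega$ the set of all columns and $s=R$. Then

$$T\le K^\theta(\log K)^{O(1)},\qquad n=n_A+N\le2K^{1+\theta}.$$

Since $N\ge K^{1-\theta}$ and $\theta=\eta/4$, we have $T\le N^\eta$ and $n\le N^{1+\eta}$ for large $m$.

**Parameters for (b).** Use Proposition 6 directly, with $h=2$, $q=m^3$, $k=\lceil m^{\beta/2}\rceil$, $K=K_0$ and $s=m^4$. The running time is $2^{O(k\log m)}\le2^{O(m^\beta)}$. We have $T\le m^{O(1)}$ and $\log_2N\ge(k-3)/2$. Therefore $T\le(\log N)^{O(1)}$. ∎

## 4. Proof of Theorem 4

Apply Theorem 3 with $\theta=\eta/7$, and put $\nu=1/(6KR^3)$. Consider the following linear forms in $w$.

- **Hard forms**, each repeated $K$ times: $\nu w_0+w_i$ for every column $i$, and $\nu w_0\pm(Aw)_l$ for every row $l$.
- **Soft forms**, each taken once: $\nu w_0-w_i$ for every column $i$.

Each coefficient vector has $\ell_1$ norm at most $2R$. Divide these vectors by $4R$ to obtain the $\zeta^j$. Put $\gamma=1/(25KR^5)$.

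Suppose $\varphi$ is satisfiable. At the sparse solution $x$, all forms have value at least $\nu$, except for at most $R$ soft forms. So $w=x/R$ has $\|w\|_1\le1$, and $w^\top\zeta^j\ge\nu/(4R^2)>\gamma$ with at most $R$ exceptions.

Suppose $\varphi$ is unsatisfiable. We claim that every $w$ makes at least $K/2$ forms nonpositive. This is clear if some hard form is nonpositive.

Otherwise, the hard form for column $0$ gives $w_0>0$, and we rescale so that $w_0=1$. Let $x$ be the positive part of $w$. The hard forms give $\|x-w\|_\infty\le\nu$ and $\|Aw\|_\infty\le\nu$. Hence

$$\|Ax\|_1\le KR(\nu+R\nu)\le2KR^2\nu.$$

If $v$ soft forms are nonpositive, then $x_i<\nu$ for all but $v$ columns. By (4),

$$1\le\frac vK+KR\nu+2KR^3\nu\le\frac vK+\frac12.$$

This proves the claim. Finally, $R\le K^{\eta/7}$ implies $K/(2R)>(1/\gamma)^{1-\eta}$ for large $m$.

**Chance constraints with $S=\mathbb R^n$.** Use the constraint $\xi^\top x\le-1$ with samples $-\zeta^j$. Put $\varepsilon=2R/N$ and $\delta=\gamma R/(2N)$, so that $\kappa=4/\gamma$.

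In the satisfiable case, $x=2w/\gamma$ has $d_j\ge\gamma/2$ with at most $R$ exceptions. It is therefore feasible by (2). In the unsatisfiable case, every $x$ has $V_0(x)>(1/\gamma)^{1-\eta}\varepsilon/2$. Since $\eta$ is arbitrary, the assertion follows.

**Learning.** Let $\mathrm{OPT}_\gamma$ be the least probability of margin at most $\gamma$, over weight vectors of Euclidean norm at most 1. A proper learner with ratio $\alpha$ outputs, with high probability, a halfspace of error at most $\alpha\,\mathrm{OPT}_\gamma+\tau$. It runs in time $\operatorname{poly}(n,1/\gamma,1/\tau)$.

Run such a learner with $\tau=1/N$ on the uniform distribution over the examples $(\zeta^j,+1)$ and $(-\zeta^j,-1)$. In the satisfiable case, $\mathrm{OPT}_\gamma\le R/N$.

If a halfspace has normal $w$ and $w^\top\zeta^j\le0$, it misclassifies at least one example of the $j$th pair. So in the unsatisfiable case, every halfspace has error greater than $(1/\gamma)^{1-\eta}R/(2N)$.

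The error of the output can be computed exactly. A learner with ratio $(1/\gamma)^{1-2\eta}$ would therefore put 3SAT in RP. Again $\eta$ is arbitrary. ∎

## 5. Proof of Theorem 1

### 5.1 The guarantee

The inclusion $Z_{\rm CVaR}(\varepsilon^*)\subseteq Z(\varepsilon^*)$ follows from (2) and (3).

For the other inclusion, let $x\in Z(\varepsilon)$. We may assume $a(x)\ne0$. Take $\gamma$ as in (2).

Some $d_j$ is positive, since otherwise (2) would read $\delta+\gamma\le\varepsilon\gamma$. If $\gamma>\max_jd_j$, lower $\gamma$ to $\max_jd_j$. This preserves (2), because the left side falls at rate 1 and the right side at rate $\varepsilon$.

So we may assume $\max_jd_j\ge\gamma$. The signed distance is 1-Lipschitz in the sample, and the samples have diameter at most 1. Hence every $d_j\ge\gamma-1$.

Let $\pi$ be the fraction of samples with $d_j<0$. By (2), $0\le\pi\le\varepsilon-\delta/\gamma$. We also have

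$$(\gamma-d_j)_+=(\gamma-d_j^+)_++(-d_j)_+.$$

Therefore

$$\frac{\delta+\mathbb E_j(\gamma-d_j)_+}{\gamma}\le\varepsilon+\Big(\varepsilon-\frac\delta\gamma\Big)\Big(\frac1\gamma-1\Big)_+.$$

If $\delta\ge\varepsilon$, then $\gamma\ge1$ and the last term vanishes. Otherwise that term is at most

$$\max_u\,(\varepsilon-\delta u)(u-1)=\frac{(\varepsilon-\delta)^2}{4\delta}=\varepsilon^*-\varepsilon.$$

In both cases $x\in Z_{\rm CVaR}(\varepsilon^*)$ by (3).

### 5.2 The matching lower bound

We may assume $\varepsilon^*<1$. Indeed, if $\varepsilon^*\ge1$, decrease $\varepsilon$ to a rational value above $\delta$ for which $\varepsilon'<\varepsilon^*<1$. This only strengthens the claim.

Put

$$\gamma=\frac{2\delta}{\varepsilon+\delta},\qquad\omega=\frac{\varepsilon^2-\delta^2}{4\delta}.$$

Then $\gamma,\omega\in(0,1)$, and direct calculation gives

$$\delta+\omega\gamma^2=\varepsilon\gamma,\qquad\omega+\delta/\gamma=\varepsilon^*.\tag{11}$$

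By increasing $\varepsilon'$ if necessary, we may assume $\omega\le\varepsilon'<\varepsilon^*$. Write $\gamma=P/Q$ with positive integers $P,Q$. Apply Fact C with $\sqrt s<\gamma(\varepsilon^*-\varepsilon')$.

**The polytope.** For each vertex $v$, the variables form a probability vector $\mu_v$ on $\Sigma$. For each edge $e=(u,v)$, require that $\mu_v$ be the image of $\mu_u$ under $\pi_e$.

Create an *active* sample $j=(e,\chi)$ for each edge $e=(u,v)$ and each map $\chi:\Sigma\to[Q]$. Put

$$z_j=\mu_v\{l\in\Sigma:\chi(l)\le P\}\in[0,1].$$

Repeat the active samples equally often, and add *passive* samples with $z_j=0$, so that the active fraction is exactly $\omega$. The size is polynomial because $\Sigma$, $Q$ and $\omega$ are fixed.

**The chance constraint.** In both models we arrange that $d_j=\gamma-z_j$.

- *Individual, $p=1$.* The decision consists of the $\mu_v$ and the coordinates $2z_j-1$. Sample $j$ is half the unit vector of its coordinate, and $b=\gamma-1/2$. Every feasible decision has $\ell_\infty$ norm exactly 1, because there is a passive sample.
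- *Joint right-hand, $p=\infty$.* Take $I=N$. Sample $j$ is the $j$th unit vector, and $b_i=1+\gamma-z_i$.

In both cases the samples have diameter 1.

**Completeness.** A labeling that satisfies all edges gives point masses $\mu_v$. Then $z$ is a 0/1 vector, and the fraction of ones is $\omega\gamma$. The first identity in (11) is exactly condition (2).

**Soundness.** Take any point of the polytope, and label the vertices independently according to the $\mu_v$. An edge $e=(u,v)$ is satisfied with probability $\|\mu_v\|_2^2$. Hence $\mathbb E_e\|\mu_v\|_2^2\le s$.

For uniformly random $\chi$, the value $z_{(e,\chi)}$ has mean $\gamma$ and variance $\gamma(1-\gamma)\|\mu_v\|_2^2$. By Cauchy–Schwarz, the average of $|d_j|$ over the active samples is at most $\sqrt s$.

Put $\lambda_j=1$ on active samples and $\lambda_j=(\varepsilon'-\omega)/(1-\omega)$ on passive samples. Then $0\le\lambda_j\le1$ and $\mathbb E_j\lambda_j=\varepsilon'$. By (11),

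$$\mathbb E_j\lambda_jd_j^+\le\sqrt s+(\varepsilon'-\omega)\gamma=\delta+\sqrt s-\gamma(\varepsilon^*-\varepsilon')<\delta.$$

Thus, for every $t>0$,

$$\delta+\mathbb E_j(t-d_j^+)_+\ge\delta+\varepsilon't-\mathbb E_j\lambda_jd_j^+>\varepsilon't.$$

By (2), the point is not in $Z(\varepsilon')$. ∎

## 6. Proof of Theorem 5

Use the construction of Section 2.1 with the parameters of Section 2.3. Define a Boolean function of a set $J\subseteq\Omega$ by the standard local-consistency procedure [12].

Start with all pairs $(U,\tau)$ except those in $\Omega\setminus J$. Repeatedly delete a pair if one of its restrictions has been deleted, or if it has no surviving extension to some larger set of at most five queries. Accept if the empty assignment survives.

Survival in each round is an AND/OR function of survival in the previous round, and $n_0$ rounds suffice. So this function has a monotone circuit of size $n_0^{O(1)}$. Constant gates can be eliminated. If the circuit is identically zero, the next paragraph shows that $\varphi$ is unsatisfiable, and we output a fixed no-instance.

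If $y$ satisfies $\varphi$, let $J$ consist of the sketch answers induced by $y$. All assignments induced by $y$ survive, so $J$ is accepted, and $|J|\le mq\le G$.

Conversely, suppose that a set $J$ with $|J|\le K_0$ is accepted. Redefine $[E]$ to be 1 if some surviving assignment to the queries of $E$ satisfies $E$, and 0 otherwise. Surviving assignments can be extended and restricted, so (7) holds with $\rho=0$.

Repeat the induction of Section 2.2, taking $H_a$ to be the set of surviving answers to $(u,\sigma_a)$. Then $|H_a|\le K_0$, so again $|L_u|<8K_0$. Suppose $\Delta_v=\Delta_w=0$. Step 1 gives $\Delta'=0$. Next, (7) gives $[\sigma_a(Y')\notin H_a]=0$ for every $a$, and hence $[Y'\notin L_u]=0$. Step 3 then gives $\Delta_u=0$.

Thus $\Delta_o=0$. Some answer to $(o,f_o)$ survives, and by (7) the string $Y_o$ that it determines satisfies every clause. So if $\varphi$ is unsatisfiable, every accepted set has more than $K_0$ elements.

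Now replace each input by a fresh copy of the circuit, to depth $r$. This raises the minimum weight to the power $r$. The gap is at least $(K_0/G)^r$, and the size is

$$M\le(K_0G)^rn_0^{O(1)}.$$

If $k$ and then $r$ are chosen large enough, the gap exceeds $M^{1-\eta}$. ∎

## 7. Scope

These are worst-case results. They are consistent with the practical gains reported in [26] and with better guarantees under additional structure, such as covering constraints [28] or log-concave reference distributions [23]. The exact constant is established only for the two cases in Theorem 1(b). For the Euclidean metric, a polylogarithmic gap remains under the subexponential-time assumption. The learning lower bound applies to proper learners; for improper learners see [9, 24].
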